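# A rational homology sphere of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed manifold that is locally isometric to the rank two symmetric space $SL_3(\mathbf R)/SO(3)$ and has the rational homology of $S^5$. Its fundamental group is the group of norm one units of a maximal order in a cubic division algebra over $\mathbf Q$ ramified at 2 and 3. Apart from the real hyperbolic spaces, this is the only symmetric space of non-compact type in which a lattice of the connected isometry group can give a rational homology sphere. The proof needs no machine computation. We also compute the Kervaire semi-characteristic of the analogous manifold for every cubic division algebra over $\mathbf Q$.

## §1. Introduction

Let $X$ be a symmetric space of non-compact type, and let $\Gamma$ be a torsion-free cocompact lattice in the identity component of its isometry group. Can $\Gamma\backslash X$ be a rational homology sphere?

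For hyperbolic 3-space there are infinitely many examples. Emery [E] considers the problem for general $X$ and explains why the hyperbolic spaces are the main case. He proves that there is no arithmetic hyperbolic example in even dimensions greater than four. Aspherical rational homology spheres of other kinds are known in dimensions above three, for instance flat ones [Sz] and the 4-manifolds of [RT].

The real cohomology of the compact dual of $X$ embeds in that of $\Gamma\backslash X$. By a theorem of Wolf [W], this leaves one candidate besides the real hyperbolic spaces, namely $SL_3(\mathbf R)/SO(3)$. To our knowledge, neither an example nor an obstruction was known for this space.

In this paper we show that this case occurs. Let $D$ be a division algebra of degree three over $\mathbf Q$ ramified exactly at 2 and 3, and let $\Gamma$ be the group of norm one units of a maximal order. We prove that $\Gamma\backslash SL_3(\mathbf R)/SO(3)$ *is a rational homology sphere*, and that the same holds for its cyclic congruence coverings of degrees 7, 13 and 91. These are closed non-positively curved rational homology spheres whose fundamental groups have Kazhdan's property (T). This settles the problem for every $X$ other than the real hyperbolic spaces of dimension at least four, about which we prove nothing.

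The proof translates the statement into the non-existence of certain cusp forms on $GL_3$. Calegari and Dunfield [CD] made a translation of this kind in dimension three. We exclude the cusp forms by the positivity method of Stark and Odlyzko [O]. This method was carried over to other $L$-functions by Mestre [Me], and applied to cuspidal cohomology by Fermigier [Fe] and, using Rankin–Selberg $L$-functions, by Miller [Mi]. The device of treating several cusp forms at once appears in [CL, Chapter 9], where it is credited to Taïbi. Cusp forms on $GL_3$ of small level have also been computed by machine [GKTV]; we do not use these computations.

As a complement, we compute the Kervaire semi-characteristic for all cubic division algebras over $\mathbf Q$. At most three discriminants can give a rational homology sphere from a maximal order, but infinitely many give an odd semi-characteristic. A formula of Farber and Turaev [FT] then forces non-zero homology in many coverings.

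The paper is organized as follows. In Section 2 we define the manifolds and state the main theorem. In Section 3 we express their cohomology through cusp forms and compute the relevant conductors. In Section 4 we prove a lower bound for conductors, and in Section 5 we deduce the main theorem. Section 6 treats the semi-characteristic.

## §2. The manifolds. Main theorem

From now on $X=SL_3(\mathbf R)/SO(3)$, which has dimension five. We use standard facts on arithmetic groups, such as strong approximation, as in [PR].

**2.1. The manifolds $M_D$.** Let $D$ be a central division algebra of degree three over $\mathbf Q$, and let $d$ be the product of the primes at which it ramifies. Every square-free $d$ with at least two prime factors occurs. Since the degree is odd, $D\otimes\mathbf R\cong M_3(\mathbf R)$. Choose a maximal order $\mathcal O\subset D$ and set
$$\Gamma=\{x\in\mathcal O:\ \mathrm{Nrd}(x)=1\}\subset SL_3(\mathbf R).$$
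This is a lattice, and it is cocompact because $D$ is a division algebra.

The group $\Gamma$ is torsion-free. Indeed, an element of finite order generates a field of degree 1 or 3. This field has a real embedding, so the element is $\pm1$, and $\mathrm{Nrd}(-1)=-1$. Thus
$$M_D=\Gamma\backslash X$$
is a closed orientable aspherical 5-manifold.

**2.2. A covering of degree 91.** Suppose that $d=6$. For $p=2,3$, let $\mathcal P_p$ be the maximal ideal of $\mathcal O_p$, so that $\mathcal O_p/\mathcal P_p\cong\mathbf F_{p^3}$. Set $K'_p=\mathbf Z_p^\times(1+\mathcal P_p)$. This is a normal subgroup of $D_p^\times$, and
$$C_p=\mathcal O_p^\times/K'_p=\mathbf F_{p^3}^\times/\mathbf F_p^\times$$
is cyclic of order 7 for $p=2$ and of order 13 for $p=3$. For the other primes set $K'_p=\mathcal O_p^\times$, and let $K'=\prod_pK'_p$.

Since $\mathrm{Nrd}(1+\mathcal P_p)=1+p\mathbf Z_p$ and $\mathrm{Nrd}(-1)=-1$, we have $\mathrm{Nrd}\,K'=\hat{\mathbf Z}^\times$. By strong approximation, $\Gamma$ therefore maps onto $C=C_2\times C_3\cong\mathbf Z/91$. We denote by $M'\to M_D$ the corresponding covering.

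**2.3. Main Theorem.** *Let $d=6$. Then $H_*(M';\mathbf Q)\cong H_*(S^5;\mathbf Q)$. Consequently $M_D$ and its coverings of degrees 7, 13 and 91 lying under $M'$ are rational homology spheres.*

The second assertion follows from the first by transfer. The first is proved in Section 5.

**2.4. Corollary.** *Let $Y$ be a symmetric space of non-compact type which is not a real hyperbolic space. The identity component of its isometry group contains a torsion-free cocompact lattice $\Lambda$ with $\Lambda\backslash Y$ a rational homology sphere if and only if $Y=SL_3(\mathbf R)/SO(3)$.*

*Proof.* Invariant forms on $Y$ are harmonic. Hence the real cohomology of the simply connected compact dual of $Y$ embeds in that of $\Lambda\backslash Y$. By [W], a simply connected compact symmetric space with the real cohomology of a sphere is a sphere or $SU(3)/SO(3)$. This proves the necessity. The sufficiency is Theorem 2.3. ∎

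## §3. Cohomology and cusp forms

In this section we describe the cohomology of $M_D$ and $M'$ in terms of cusp forms on $GL_3$.

**3.1. Adelic description.** Let $\mathbf A$ be the ring of adeles of $\mathbf Q$. Let $K$ be $\hat{\mathcal O}^\times$ or, when $d=6$, the group $K'$. Write $M_K$ for $M_D$ or $M'$ accordingly. In both cases $K$ contains $\hat{\mathbf Z}^\times$ and $\mathrm{Nrd}\,K=\hat{\mathbf Z}^\times$.

Strong approximation gives $(D\otimes\mathbf A_f)^\times=D^\times K$. Moreover $D^\times\cap K=\{\pm1\}\times(\Gamma\cap K)$. Hence
$$M_K=D^\times\backslash(D\otimes\mathbf A)^\times/\,\mathbf R_{>0}\,SO(3)\,K.\tag{3-1}$$
The deck group of $M'\to M_D$ acts by right translations.

**3.2. Weight zero.** For $a\in\frac12\mathbf Z$, $a\ge0$, let $I_a$ be the representation of the Weil group of $\mathbf R$ induced from the character $(z/|z|)^{2a}$ of $\mathbf C^\times$. Its $L$-factor is $\Gamma_{\mathbf C}(s+a)$, where
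$$\Gamma_{\mathbf R}(s)=\pi^{-s/2}\Gamma(s/2),\qquad \Gamma_{\mathbf C}(s)=2(2\pi)^{-s}\Gamma(s).$$
We say that a cuspidal automorphic representation $\Pi$ of $GL_3(\mathbf A)$ has *weight zero* if its central character is trivial and $\Pi_\infty$ has Langlands parameter $I_1\oplus\mathrm{sgn}$.

We use two known results.

(a) There are exactly two irreducible unitary representations of $SL_3(\mathbf R)$ with non-zero $(\mathfrak{sl}_3,SO(3))$-cohomology [VZ], [BW]. The trivial representation has one-dimensional cohomology in degrees 0 and 5. The other is tempered and has one-dimensional cohomology in degrees 2 and 3. Its extension to $GL_3(\mathbf R)=\mathbf R^\times\times SL_3(\mathbf R)$ with trivial central character has parameter $I_1\oplus\mathrm{sgn}$.

(b) Discrete automorphic representations $\sigma$ of $(D\otimes\mathbf A)^\times$ occur with multiplicity one. Those which are not one-dimensional correspond bijectively to the cuspidal representations $\Pi$ of $GL_3(\mathbf A)$ that are square-integrable at all $p\mid d$. Here $\Pi_v=\sigma_v$ for $v\nmid d$, and $\Pi_p$ is the local Jacquet–Langlands transfer of $\sigma_p$ for $p\mid d$. See [Ba]. (As 3 is prime, the residual spectrum of $GL_3$ consists of characters [MW].)

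**3.3. Lemma.** *We have $b_1(M_K)=b_4(M_K)=0$ and $b_2(M_K)=b_3(M_K)$. There is an isomorphism, equivariant for $\hat{\mathcal O}^\times/K$,*
$$H^2(M_K;\mathbf C)\cong\bigoplus_\sigma\sigma_f^K,\tag{3-2}$$
*where $\sigma$ runs over the representations corresponding under (b) to cuspidal representations of weight zero.*

*Proof.* Matsushima's formula [BW], applied to (3-1), gives
$$H^*(M_K;\mathbf C)=\bigoplus_\sigma H^*(\mathfrak{sl}_3,SO(3);\sigma_\infty)\otimes\sigma_f^K,$$
where $\sigma$ is trivial on $\mathbf R_{>0}$. Suppose that $\sigma$ contributes. Its central character is trivial on $\mathbf Q^\times\mathbf R_{>0}\hat{\mathbf Z}^\times=\mathbf A^\times$.

If $\sigma=\chi\circ\mathrm{Nrd}$, then $\chi=1$, because $\mathrm{Nrd}\,K=\hat{\mathbf Z}^\times$. This accounts for $H^0$ and $H^5$. Otherwise $\sigma$ corresponds to a cuspidal $\Pi$. Then $\sigma_\infty=\Pi_\infty$ is generic, so it is the second representation in (a). ∎

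**3.4. Local components.** Let $\sigma$ contribute to (3-2), and let $\Pi$ be its transfer. For $p\nmid d$ the representation $\Pi_p$ is unramified. For $p\mid d$ there are two possibilities.

- *The group $\mathcal O_p^\times$ acts trivially on $\sigma_p$.* Then $\sigma_p$ is an unramified character, and $\Pi_p$ is an unramified unitary twist of the Steinberg representation. We say that $\Pi_p$ has *type* 1. This is the only possibility when $K=\hat{\mathcal O}^\times$.

- *We have $K=K'$, and $\sigma_p$ contains a non-trivial character $\theta$ of $C_p$.* Then $\theta\ne\theta^p$, and $\sigma_p|_{\mathcal O_p^\times}=\theta\oplus\theta^p\oplus\theta^{p^2}$. The representation $\Pi_p$ is supercuspidal of depth zero. Its parameter has trivial monodromy operator and restricts to tame inertia as $\theta\oplus\theta^p\oplus\theta^{p^2}$; see [BH]. We say that $\Pi_p$ has *type* $\theta$.

Thus types are the orbits of $\theta\mapsto\theta^p$ on the characters of $C_p$. There are two non-trivial types for $p=2$ and four for $p=3$.

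**3.5. Lemma.** *Let $\Pi_p$ and $\Pi'_p$ be as in 3.4. The conductor exponent of $\Pi_p\times\Pi_p'^{\vee}$ is 6 if their types are equal, and 9 if their types are distinct and non-trivial. If $\Pi_p$ has type 1, then*
$$L(s,\Pi_p\times\Pi_p^\vee)=\prod_{j=0}^2(1-p^{-s-j})^{-1}.\tag{3-3}$$

*Proof.* Conductors and $L$-factors of pairs are those of the tensor product of the parameters. Let $S_r$ be the $r$-dimensional special representation of the Weil–Deligne group. It has conductor exponent $r-1$ and $L$-factor $(1-p^{-s-(r-1)/2})^{-1}$. For type 1, the tensor product is an unramified twist of $S_3\otimes S_3=S_1\oplus S_3\oplus S_5$, and the twist is trivial when $\Pi'_p=\Pi_p$. This gives the exponent $0+2+4=6$ and formula (3-3).

For non-trivial types, the tensor product is tame and has trivial monodromy. Its conductor exponent is 9 minus the dimension of the inertia invariants. This dimension is 3 for equal types and 0 for distinct types. ∎

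## §4. A lower bound for conductors

In this section we prove the analytic inequality on which the main theorem rests. It compares the logarithmic derivative of a Rankin–Selberg $L$-function at the points 2 and 3.

**4.1. Rankin–Selberg $L$-functions.** Let $\Pi_1,\dots,\Pi_m$ be pairwise non-isomorphic cuspidal representations of weight zero. Let $N_{ij}$ be the conductor and $L_{ij}(s)$ the finite part of the $L$-function of $\Pi_i\times\Pi_j^\vee$. Since
$$(I_1\oplus\mathrm{sgn})^{\otimes2}=I_2\oplus I_1\oplus I_1\oplus I_0\oplus1,$$
all these pairs have the same archimedean factor
$$L_\infty(s)=\Gamma_{\mathbf C}(s+2)\,\Gamma_{\mathbf C}(s+1)^2\,\Gamma_{\mathbf C}(s)\,\Gamma_{\mathbf R}(s).$$
Set
$$\xi(s)=\big(s(s-1)\big)^m\prod_{i,j}N_{ij}^{s/2}L_\infty(s)L_{ij}(s).$$

We need the following facts; see [JPS], [JS], [MW], [GS], and the summary in [RS, §2]. The function $\xi$ is entire of order one. It satisfies $\xi(1-s)=\varepsilon\,\xi(s)$ with a constant $\varepsilon$, and its zeros lie in the strip $0\le\mathrm{Re}\,s\le1$. Only the $m$ diagonal factors have poles, because the central characters are trivial.

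For $\mathrm{Re}\,s>1$ we write
$$-\frac1{m^2}\sum_{i,j}\frac{L'_{ij}}{L_{ij}}(s)=\sum_{n\ge2}c(n)\,n^{-s}.\tag{4-1}$$
The coefficients $c(n)$ are non-negative [HR, Lemma a]. For example, at an unramified prime $c(p^k)=m^{-2}\,|\sum_i\mathrm{tr}\,A_{i,p}^k|^2\log p$, where $A_{i,p}$ is the Satake parameter of $\Pi_{i,p}$. Finally, set
$$\nu=\frac1{m^2}\sum_{i,j}\log N_{ij}.$$

**4.2. Theorem.** *In the situation of 4.1,*
$$\nu+\frac5m\ \ge\ \kappa+\sum_{n\ge2}c(n)\Big(\frac5{n^2}-\frac3{n^3}\Big),\tag{4-2}$$
*where, with $\gamma$ denoting Euler's constant,*
$$\kappa=9(\gamma+\log\pi)+5\log2-\frac{53}{12}>14.53 .$$
*Every term of the series in (4-2) is non-negative.*

*Proof.* Put $Z=\xi'/\xi$, and put $w_\rho=\rho(1-\rho)$ for each zero $\rho$ of $\xi$. The functional equation gives $Z(1-s)=-Z(s)$. The Hadamard factorization of $\xi$ then yields
$$2Z(s)=\sum_\rho\Big(\frac1{s-\rho}+\frac1{s-1+\rho}\Big)=(2s-1)\sum_\rho\frac1{s(s-1)+w_\rho},$$
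and the last series converges absolutely. Therefore
$$5Z(2)-3Z(3)=30\sum_\rho\frac1{(2+w_\rho)(6+w_\rho)}.\tag{4-3}$$

Write $\rho=\beta+it$ and $w_\rho=x+iy$. Then $x=\beta(1-\beta)+t^2$ and $y=t(1-2\beta)$. Since $0\le\beta\le1$, we have $y^2\le t^2\le x$. Hence
$$\mathrm{Re}\,\big((2+w_\rho)(6+w_\rho)\big)=12+8x+x^2-y^2>0.$$
So every term in (4-3) has positive real part, and
$$\mathrm{Re}\,\big(5Z(2)-3Z(3)\big)\ge0.\tag{4-4}$$

On the other hand, for real $s>1$ the definition of $\xi$ gives
$$\frac{Z(s)}{m^2}=\frac1m\Big(\frac1s+\frac1{s-1}\Big)+\frac\nu2+A(s)-\sum_nc(n)n^{-s},\tag{4-5}$$
where $A=L'_\infty/L_\infty$. In terms of the digamma function $\psi$,
$$A(s)=\psi(s+2)+2\psi(s+1)+\psi(s)+\tfrac12\psi(s/2)-4\log2-\tfrac92\log\pi .$$
Using $\psi(k)=1+\frac12+\dots+\frac1{k-1}-\gamma$ and $\psi(3/2)=2-\gamma-2\log2$, we find
$$A(2)=\tfrac{35}6-\tfrac92(\gamma+\log\pi)-4\log2,\qquad A(3)=\tfrac{33}4-\tfrac92(\gamma+\log\pi)-5\log2 .$$
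Thus $5A(2)-3A(3)=-\kappa$.

In the combination $5Z(2)-3Z(3)$, the first term of (4-5) contributes $(5\cdot\frac32-3\cdot\frac56)/m=5/m$, and the second contributes $\nu$. Now (4-2) follows from (4-4).

The bound on $\kappa$ follows from $\gamma>0.577$, $\log\pi>1.144$ and $\log2>0.693$. ∎

## §5. Proof of Theorem 2.3

**5.1. Reduction to characters.** By Lemma 3.3 it suffices to show that $H^2(M';\mathbf C)=0$. Suppose not. Then some character $\theta=(\theta_2,\theta_3)$ of $C=C_2\times C_3$ occurs in $H^2(M';\mathbf C)$.

The action of $C$ is defined on $H^2(M';\mathbf Q)$. Hence $\theta^a$ also occurs for every $a$ prime to 91. By (3-2) and 3.4, for each such $a$ there is a cuspidal representation of weight zero which is unramified outside $\{2,3\}$ and has type $\theta_2^a$ at 2 and type $\theta_3^a$ at 3.

We distinguish three cases, and use the bounds
$$0.693<\log2<0.694,\qquad1.098<\log3<1.099 .$$

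**5.2. The case $\theta_2=\theta_3=1$.** Apply Theorem 4.2 to a single representation, so that $m=1$. By Lemma 3.5, $\nu=6\log6$. The left side of (4-2) is
$$6\log6+5<15.76 .$$
By (3-3), $c(p)=(1+p^{-1}+p^{-2})\log p$ for $p=2,3$. Keeping only the terms $n=2,3$, we see that the right side is at least
$$\kappa+\frac74\cdot\frac78\,\log2+\frac{13}9\cdot\frac49\,\log3>14.53+1.06+0.70=16.29 .$$
This is a contradiction.

**5.3. The case $\theta_2\ne1$, $\theta_3=1$.** The characters $\theta_2$ and $\theta_2^{-1}$ have different types, since $-1$ is not a power of 2 modulo 7. We obtain $m=2$ non-isomorphic representations.

By Lemma 3.5, the exponent of 3 in every $N_{ij}$ is 6. The exponent of 2 is 6 for $i=j$ and 9 for $i\ne j$. Hence
$$\nu+\frac5m=\frac{15}2\log2+6\log3+\frac52<14.30<\kappa,$$
which contradicts (4-2).

**5.4. The case $\theta_3\ne1$.** Choose four exponents $a\equiv1\pmod 7$ representing the four cosets of $\{1,3,9\}$ in $(\mathbf Z/13)^\times$. We obtain $m=4$ representations. They have the same type at 2, and pairwise distinct non-trivial types at 3.

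The exponent of 2 in every $N_{ij}$ is 6. The average exponent of 3 is $(6+3\cdot9)/4=33/4$. Hence
$$\nu+\frac5m=6\log2+\frac{33}4\log3+\frac54<14.49<\kappa,$$
which again contradicts (4-2).

All cases are impossible, so $H^2(M';\mathbf C)=0$. ∎

## §6. Semi-characteristics

In this section $D$ is an arbitrary cubic division algebra over $\mathbf Q$. Recall that the Kervaire semi-characteristic of a closed orientable 5-manifold $M$ is $s\chi(M)=b_0+b_2+b_4$, taken modulo 2. Let $g(d)$ be the number of newforms of weight two on $\Gamma_0(d)$.

**6.1. Theorem.** *We have $b_2(M_D)\ge g(d)$ and $b_2(M_D)\equiv g(d)\pmod2$. In particular,*
$$s\chi(M_D)\equiv1+g(d)\pmod2.\tag{6-1}$$

*Proof.* Let $\mathcal S$ be the set of cuspidal representations of weight zero which are unramified at all $p\nmid d$ and are unramified twists of the Steinberg representation at all $p\mid d$. By Lemma 3.3 and 3.4, $b_2(M_D)=|\mathcal S|$. Passing to the contragredient is an involution of $\mathcal S$. It suffices to show that this involution has exactly $g(d)$ fixed points.

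Let $f$ be a newform of weight two on $\Gamma_0(d)$. It has a Steinberg component, so it is not dihedral. Its adjoint lift [GJ] is therefore cuspidal. This lift is self-dual, and it lies in $\mathcal S$ because $\mathrm{Ad}\,I_{1/2}=I_1\oplus\mathrm{sgn}$ and $\mathrm{Ad}\,S_2=S_3$.

Conversely, a self-dual cuspidal representation $\Pi$ of $GL_3(\mathbf A)$ with trivial central character is the adjoint lift of a cuspidal representation $\tau$ of $GL_2(\mathbf A)$, and $\tau$ is unique up to twist [R]. Let $\Pi\in\mathcal S$ be self-dual. Comparing local parameters shows the following:

- for $p\nmid d$, $\tau_p$ is a twist of an unramified representation;
- for $p\mid d$, $\tau_p$ is a twist of the Steinberg representation;
- the parameter of $\tau_\infty$ is a twist of $I_{1/2}$.

Since $\mathbf A^\times=\mathbf Q^\times\times\mathbf R_{>0}\times\hat{\mathbf Z}^\times$, there is exactly one twist of $\tau$ for which all these twisting characters at the finite places are unramified and the central character is trivial on $\mathbf R_{>0}$. This twist has trivial central character, and it is generated by a newform of weight two on $\Gamma_0(d)$. So the adjoint lift is a bijection from the newforms onto the fixed points. ∎

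**6.2. Corollary.** *(1) If $M_D$ is a rational homology sphere, then $d\in\{6,10,22\}$.*

*(2) If $d=6$, or if $d=2q$ with $q\equiv13\pmod{24}$ prime, then $M_D$ does not admit two everywhere independent vector fields.*

*Proof.* By [Ma], the only square-free $d$ with at least two prime factors and $g(d)=0$ are 6, 10 and 22. This gives (1).

For $q\equiv1\pmod{12}$, the dimension formula of [Ma] gives $g(2q)=1+(q-1)/12$. This number is even when $q\equiv13\pmod{24}$. So $s\chi(M_D)$ is odd in the cases listed in (2). By a theorem of Atiyah [At], a closed orientable manifold of dimension $4k+1$ with two everywhere independent vector fields has even semi-characteristic. ∎

**6.3. Theorem.** *Let $F$ be a flat real vector bundle over $M_D$ with orthogonal structure group and without non-zero flat sections. Then*
$$\dim H_2(M_D;F)\equiv(1+g(d))\cdot\dim F\pmod2 .$$

*Proof.* Write $M=M_D$. By [FT, Theorem 11.2], for every flat orthogonal bundle over a closed connected orientable 5-manifold,
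$$\sum_{i=0}^2\dim H_{2i}(M;F)\equiv\langle w_1(F)\cup w_4(M),[M]\rangle+s\chi(M)\cdot\dim F\pmod2.\tag{6-2}$$
Here $H_0(M;F)=0$ by assumption. Also $H_4(M;F)\cong H^1(\Gamma;F)=0$, since $\Gamma$ has property (T).

The tangent bundle of $M$ is the traceless symmetric square of the 3-plane bundle $E$ associated with the principal $SO(3)$-bundle $\Gamma\backslash SL_3(\mathbf R)\to M$. On the diagonal subgroup $(\mathbf Z/2)^2\subset SO(3)$, the traceless symmetric square of $\mathbf R^3$ is the sum of $\mathbf R^3$ and two trivial lines. This subgroup detects the mod 2 cohomology of $BSO(3)$. Hence $w(M)=w(E)$, and so $w_4(M)=0$.

The claim now follows from (6-1) and (6-2). ∎

**6.4. Example.** Let $d=6$, and let $\tilde M\to M_D$ be a finite regular covering with group $G$. By Theorem 6.3, every non-trivial irreducible real representation of $G$ of odd dimension occurs in $H_2(\tilde M;\mathbf R)$ with odd multiplicity. For the principal congruence covering of prime level $\ell\ge5$, we have $G=SL_3(\mathbf F_\ell)$, and the Steinberg representation gives $b_2(\tilde M)\ge\ell^3$. The group $\mathbf Z/91$ of Theorem 2.3 has no such representation.

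**6.5. Questions.** The method of Section 5 does not decide the cases $d=10$ and $d=22$. By Theorem 6.1, $b_2(M_D)$ is even in both. Are these manifolds rational homology spheres? Are there infinitely many rational homology spheres locally isometric to $SL_3(\mathbf R)/SO(3)$?
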